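# A finitely presented group with generically undecidable word problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a finitely presented group whose word problem is undecidable on every generic set of words, for every finite generating set. In fact, every partial algorithm for its word problem halts on a set of lower density zero. This solves a problem of Gilman, Miasnikov and Osin.

## 1. Introduction

Let S be a finite generating set of a group. For a set W of words over S^{±1}, let d_n(W) be the proportion of words of length at most n that lie in W. The set W is *generic* if d_n(W) → 1. A *partial algorithm* for the word problem may diverge, but never answers wrongly.

**Previous results.** Kapovich, Myasnikov, Schupp and Shpilrain [KMSS] showed that the word problem is decidable on a generic set in many groups, including Boone's group with undecidable word problem. Gilman, Miasnikov and Osin [GMO, Problem 7.3] asked for a finitely presented group whose word problem is undecidable on every generic set, for some given generating set.

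Myasnikov and Osin [MO] constructed infinite *recursively* presented groups in which no infinite set of distinct elements can be enumerated. Carnevale and Cavaleri [CC] proved that these groups have generically undecidable word problem, and recorded the finitely presented case as open. Cavaleri [C] found finitely presented groups in which equality is undecidable on W×W for every generic W. That property is equivalent to ordinary undecidability of the word problem [CC], so it does not answer the question.

**Theorem.** *There is an infinite finitely presented group Γ such that, for every finite generating set S, the halting set W of every partial algorithm for the word problem over S satisfies*

liminf d_n(W) = 0.

*The word problem of Γ is not decidable on any generic set, whether the inputs are all words or only freely reduced words.*

We do not prove that the upper density is zero.

**Method.** We treat every finite generating set, in the spirit of Astor's idea [A] that smallness in density should be demanded under every coding of the input and treated as an immunity property. Astor shows that every infinite computably enumerable (c.e.) set becomes generic under some computable permutation. This applies to the set of trivial words, so the codings we allow are the finite generating sets. We obtain the corresponding immunity by diagonalization: for each coding and each sufficiently dense c.e. set, we make one word of the set trivial.

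The new difficulty is to do this with a finite presentation. We build a machine into the presentation (§2). A random word then involves the machine's own generators. We split each of them into a finite part and a tail, and construct an action in which the tails cancel in pairs, whatever they are (§3). The machine can then derive the desired relation (§4). Almost all words can be treated this way (§5), and §6 carries out the diagonalization.

We also borrow Post's simple-set argument, self-similar copies as in Thompson's groups, the Eilenberg swindle, small cancellation, and cut times of random walks on trees. Besides standard probability and the recursion theorem, we use two results.

- A finitely generated group with decidable word problem embeds without distortion in a finitely presented group with decidable word problem [BORS, Theorem 1.1].
- The averaging operator on the 3-regular tree has norm 2√2/3 [K].

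All actions are on the right.

## 2. The group

### Lines and indices

Fix a computable table U: ℤ² → {0,1,2} as follows. For each program Π and each d ≥ 1, one row with nonnegative number records the words over {x_0,…,x_{d−1}} that Π enumerates. A word enumerated at step s is written to the right of position s and of all earlier words. Each letter x_k is written as a 1 in a position congruent to k modulo d, and the word is terminated by a 2. The other entries of the row are 0. The negative rows are filled so that every finite two-dimensional pattern occurs.

The set of *lines* is 𝓛 = {∗} ∪ (ℤ²×{1,2,3,4}). The last coordinate is the *track*. Let P ≤ Sym(𝓛) be generated by:

- the two coordinate shifts, where ϑ denotes the shift along rows;
- σ, which exchanges tracks 1 and 2;
- π, which exchanges tracks 1 and 3 where U = 1;
- π′, which exchanges tracks 1 and 4 where U = 2;
- the transpositions τ_ℓ = (∗ ℓ), of which four suffice. We put τ_∗ = 1.

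The word problem of P is decidable. Test a word of length n directly on ∗ and on the lines within distance n of the origin. For the other lines, test it on all patterns of radius n.

By [BORS], P is an undistorted subgroup of a finitely presented group K with decidable word problem. Membership in P is therefore decidable, and the induced K-set Y = 𝓛×_P K ⊃ 𝓛 is computable.

Let K act on Y×ℕ by acting on Y×{0} = Y and fixing everything else. Each generator k is then the product of four involutions: (υ,2n) ↔ (υk,2n+1); the same with k = 1; (υ,2n+1) ↔ (υk,2n+2); and the same with k = 1.

The set of *indices* is Y×ℕ×ℤ. It contains 𝓛×ℤ. Let λ add 1 to the last coordinate. Put ∗′ = (−1,0,1), a line in row −1, and let λ′ be the cycle

… → (∗,1) → (∗,0) → (∗′,0) → (∗′,1) → ….

Each of λ and λ′ is a product of two reflections. These reflections and the involutions above are the *index involutions*.

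Now fix a program Π, and let d be the size of the alphabet A defined below. It does not depend on Π. Write ℓ(i,k) for the line in position i and track k of the row of (Π,d). Indices on these lines or on ∗ are *active*. Indices on the line (−1,0,2) are *port indices*.

Let ‖(υ,n,l)‖ be |l| plus the distance from υ to {∗′,ℓ(0,4)} in the Schreier graph of K. Index involutions change this norm by a bounded amount. An element of K that maps a line of 𝓛 into 𝓛 belongs to P. Since P is undistorted,

(2.1) there are O(t²) active indices of norm at most t.

### Models and letters

We add 25 *registers* 0,…,24, of norm 0. A *model* is a countable set M with:

- injections c_ι: M → M with disjoint images, one for each index or register ι;
- a permutation y_ι of M with y_ι² = 1, for each port index ι.

A model has 28 *parts*: the sets R_r = c_r(M); the union Q of the sets c_ι(M) for active ι; the corresponding union Q′ for the other indices; and the set of remaining points, called *atoms*.

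The alphabet A = {x_0,…,x_{d−1}} consists of the following involutions of M. Each fixes the points not mentioned.

- t_{r,B}, for a part B ≠ R_r, exchanges p and c_r(p) for p ∈ B.
- (r r′) exchanges c_r(p) and c_{r′}(p).
- τ° exchanges c_{(∗,0)}(p) and c_0(p).
- An index involution sends c_ι(p) to c_{ι′}(p), where ι′ is the image of ι.
- y sends c_ι(p) to c_ι(py_ι) for port indices ι.

Thus λ, λ′ and the elements of K are words over A.

A *diagonal map* f has a *value* f[ℓ], a word over A, on each active line ℓ. For ι on ℓ, it sends c_ι(p) to c_ι(p·f[ℓ]), and we write f[ι] = f[ℓ]. Let q_i be the product of the letters recorded in our row before position i. We use the following diagonal maps, whose unspecified values are empty.

- For x ∈ A, the map e_x has value x on ∗.
- The map a has value x_{i mod d} on ℓ(i,3).
- The map q has value q_i on ℓ(i,1) and q_i⁻¹ on ℓ(i,2).

The *machine letters* are the involutions e_x, a and qσ. Let X consist of A and the machine letters. We regard q as the word (qσ)σ. For a word w over A, write e(w) for its image under x ↦ e_x.

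Each letter has a formal *support*. For t_{r,B} it is R_r∪B, for (r r′) it is R_r∪R_{r′}, and for τ° it is R_0∪Q. For all other letters it is Q∪Q′.

We need some derived words. We read (r r) as 1.

- t_r = ∏_B t_{r,B}, with the factor B = Q last.
- For x ∈ X, choose R_{r′} outside the support of x, and put φ_r(x) = (r r′)t_{r′}⁻¹xt_{r′}(r r′). It sends c_r(p) to c_r(px) and fixes all other points. We give it support R_r, and extend φ_r to words letter by letter.
- For ι = (ℓ,l) ∈ 𝓛×ℤ, put τ_ι = λ^{−l}τ_ℓτ°τ_ℓλ^l. It exchanges c_ι(p) and c_0(p). Put (ι r) = (0 r)τ_ι(0 r) and [w]_ι = τ_ιφ_0(w)τ_ι.
- Let χ(r,r′,ι) be the conjugate of t_{r′,R_r} by φ_{r′}((ι r)). It exchanges c_r(p) and c_{r′}c_ι(p).

The *basic words* are x and φ_r(x) for x ∈ X. The support of a product of basic words and their inverses is the union of their supports. For example, χ(r,r′,ι) has support R_r∪R_{r′}.

### The presentation

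Let G have generators X and the following finitely many relations, which can be computed from Π. Write [x] for [x]_{(∗′,0)}.

**(R1)** Basic words have square 1. Basic words with disjoint supports commute. If the support of a basic word u misses R_r, then t_r⁻¹ut_r = φ_r(u). Also (0 r)φ_0(x)(0 r) = φ_r(x).

**(R2)** The relators of K hold. Each of ϑ, σ, π, π′, a, q commutes with τ° and every e_x. Each of a, q, e_x commutes with λ and every t_{r,Q′}. The letter a commutes with ϑ^d. With b = πaπ,

ϑqϑ⁻¹ = σbσ·q·b.

**(R3)** Let ℓ = ℓ(i,k) with 0 ≤ i < d. For f ∈ {a,q}, the word f·e(f[ℓ]) commutes with τ_ℓ. For f ∈ {a,q,e_x}, the word f·φ_0(f[ℓ]) commutes with τ_{(ℓ,0)}. The latter relation is imposed for ℓ = ∗ too.

**(R4)** For x,x′ ∈ A, we have λ′⁻¹e_xλ′ = e_x[x], the letter e_x commutes with [x′], and τ_{ℓ(0,1)}e_xτ_{ℓ(0,1)} commutes with λ′.

**(R5)** π′ commutes with q.

Relations (R1)–(R4) hold in every model, by the definitions. For the last equation of (R2), note that on ℓ(i,1) the value of b is the letter recorded at position i, if there is one. Relation (R5) holds in every model in which all words enumerated by Π act trivially. So G acts on each such model.

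**Lemma 1.**

(a) *For f ∈ {a,q,e_x} and active ι, we have f⁻¹τ_ιf = φ_0(f[ι])τ_ιφ_0(f[ι])⁻¹ in G.*

(b) *Let w be a word over A, written as a product of basic words and their inverses, whose support misses some register. If Π enumerates w, then w = 1 in G.*

*Proof.* Let f be a product of conjugates of a and q^{±1} by elements of ⟨ϑ,σ,π,π′⟩. Write f ⊢_ℓ w if f·e(w) commutes with τ_ℓ. By (R2), this relation respects products and inverses. Moreover, f ⊢_ℓ w implies u⁻¹fu ⊢_{ℓu} w for u ∈ ⟨ϑ,σ,π,π′⟩.

By (R3) and periodicity, a ⊢_ℓ a[ℓ] throughout our row. The same follows for b and σbσ. The last equation of (R2) then gives q ⊢_ℓ q[ℓ], by induction in both directions.

The same argument works with φ_0 and τ_{(ℓ,0)} in place of e and τ_ℓ, and then applies to e_x too. Conjugating by powers of λ proves (a).

Suppose position i carries a 2. We have q ⊢_{ℓ(i,4)} 1, so (R5) gives q ⊢_{ℓ(i,1)} 1. Hence e(q_i) commutes with τ_{ℓ(i,1)}, and therefore with τ_{ℓ(0,1)}. By (R4), it commutes with λ′, and so

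e(q_i) = λ′⁻¹e(q_i)λ′ = e(q_i)[q_i].

Thus φ_0(q_i) = 1. These q_i are the successive products of the enumerated words, so φ_0(w) = 1 for each enumerated w. If the support of w misses R_r, then (R1) gives w = t_rφ_r(w)t_r⁻¹ = 1. ∎

A *request* is an equation u = v between words over A whose supports miss a common register. By Lemma 1, Π can impose it on G by enumerating uv⁻¹.

Call a word *even* if each letter of X occurs an even number of times. Let **Γ** be the subgroup of G represented by even words. It is normal and of finite index, hence finitely presented. It contains A, since x ∈ A is conjugate to [x] = e_xλ′⁻¹e_xλ′.

Fix a pairing B ↔ B* of the 28 parts that pairs R_0 with R_1.

**Lemma 2.** *For each port index ι there are 14 words over A, one for each pair {B,B\*}, with the following property. In any model where y_ι exchanges paired parts, the word for {B,B\*} acts as y_ι on B∪B\* and trivially elsewhere. Its support meets at most three of R_1,…,R_24.*

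*Proof.* Assume B ≠ Q′ and choose R_r ≠ B,B*. Conjugating t_{r,B} by (ι r)y(ι r) gives the exchange p ↔ c_r(py_ι) for p ∈ B. Now conjugate by t_{r,B*}. ∎

The product of these 14 words, or its inverse, is a *spelling* of y_ι.

## 3. Closing up a word

In this section the values of the diagonal maps are assumed to have length at most some κ ≥ 1.

### Networks

A *base* is a computable model Ω with the following properties. Every point is effectively a finite string of maps c_ι applied to an atom. Only finitely many y_ι are nontrivial. There are an atom o and a *height* function ht ≥ 0, not necessarily computable, such that

ht(o) = 0, ht(c_ιp) = ht(p)+‖ι‖, and |ht(py_ι)−ht(p)| is bounded.

The initial base Ω_0 consists of all strings applied to one atom, with every y_ι trivial.

The *entries* of Ω are o, the points c_rc_r(o), and the points c_{(ℓ(0,4),0)}(o) and c_{(∗′,0)}(o). There is one in each part. They have height 0, and t_r maps all of them into R_r.

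Fix a set Z of five port indices with y_z trivial on Ω for z ∈ Z. We use z also as a letter standing for y_z.

A *partial network* is a connected graph with vertex set V. Its *ports* are the triples (p,v,z) ∈ Ω×V×Z. Each edge has a label z and joins two ports (p,v,z) and (p′,v′,z), where p and p′ lie in paired parts. Each port is used at most once.

In a *network*, every port is used. Then Ω×V is a model. The edges define y_z for z ∈ Z, and all other structure acts on the first coordinate.

The *free completion* T(Δ) of a partial network Δ is obtained by joining each unused port to the appropriate entry of a new vertex, and repeating indefinitely. Edges of Δ are *real*. The added edges are *free* and point outward. The tree below a free edge is a *branch*. Up to isomorphism, it depends only on the label and entry of its top edge.

We evaluate a word over X∪Z at a point letter by letter. A diagonal map at c_ι(p) evaluates its value at p. Looking up an edge is called a *query*. The queries of an evaluation form a walk in the graph, and each letter makes at most κ queries. No letter of X makes a query when applied to an entry.

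### Good formats

A *format* is a cyclic word

g = z_1w_1z_2w_2⋯z_mw_m

together with an integer ρ ≥ 1000 and a partition of ℤ/m into *classes*. The *markers* z_k lie in Z. The *blocks* w_k are words over X∪Z, possibly empty.

A *passage* (k,p) is the evaluation of w_k at p. Its successor is (k+1,pw_kz_{k+1}). A *strand* is a bi-infinite sequence of successive passages, considered up to shifting k by m.

The format is *good* over Ω if it satisfies (F1)–(F4).

**(F1)** Every letter of Z occurs as a marker. The block w_m is empty, and {m} is a class. Cyclically consecutive members of a class are at least ρ⁵ apart, and m ≥ ρ⁵. The product of the blocks of each class has length less than ρ/κ and reduces to the empty word by cancelling squares of letters.

**(F2)** Starting from the entry of any z_k-branch, neither w_kz_{k+1} nor w_{k−1}⁻¹z_{k−1} queries the top edge.

Suppose a strand crosses a free edge outward at marker k. At marker k+1 it crosses an edge inside that branch. This crossing is outward too: otherwise (F2) at k+1 would confine the crossing at k to the lower branch. The same holds in reverse. Thus:

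(3.1) At its markers, a strand crosses first free edges inward, then real edges, and then free edges outward. Some of these three stretches may be empty.

The continuation after an outward crossing is a *forward ray*. Up to isomorphism, it depends only on the starting marker and entry. *Backward rays* are defined by reading g backward. The *spine* of a ray is the geodesic through its marker edges. Each passage of the ray stays below the preceding marker edge and within distance ρ of it.

**(F3)** If two spine segments of ρ edges carry the same sequence of labels, then the rays are both forward or both backward, and at some position both segments have the edge of the same marker k ∈ ℤ/m.

**(F4)** Given a forward ray starting at k_0 and a backward ray starting at k_0+3ρ², there is k ∈ [k_0+ρ², k_0+2ρ²] with these properties.

- (a) Neither ray queries its edge for marker k before reaching that marker. The upper ports of these two edges lie in paired parts.
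- (b) Place the rays in disjoint branches. Remove the two edges and everything below them, join their upper ports by an edge called the *splice*, and complete freely. Let Σ consist of the splice and the edges within distance 100ρ of it that the rays queried before marker k. Then no strand of the resulting tree crosses Σ at ρ³ consecutive markers.

Since rays restart at every marker, these are finite conditions. Goodness is therefore decidable.

### Truncation

For finite E ⊂ Ω, evaluate all words of length at most ρ at points of E, in all ways in which each query is answered by a point of E or a previously queried point. Let E⁺ be the set of points of Ω that occur, including those in inner evaluations and at ports. This set is finite and computable.

Put O_1 = (entries)⁺ and O = O_1⁺. We say that a point of a network lies in O if its Ω-coordinate does.

A finite set J of indices is *adequate* if it is σ-invariant and contains Z, every ι with y_ι nontrivial on Ω, and every index appearing in a point of O. To *truncate* a diagonal map, replace its values outside J by the empty word. The truncated machine letters are still involutions.

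With truncated letters, a passage is *tame* if all points occurring in it lie in O. Otherwise it is *wild*. Rays use only points of O_1. Passages starting or ending at an edge of Σ use only points of O. Truncation therefore does not affect (F2)–(F4).

Starting from a passage (k,p), apply in cyclic order the blocks in the class of k, without any markers. By (F1), we return to (k,p). The passages so obtained form its *cycle*.

**Proposition 3.** *From Ω, a good format and an adequate J, one can compute a network whose model Ω′ is a base, and in which, for the truncated letters:*

1. *every strand has period m;*
2. *the strand and the cycle of a wild passage contain the same wild passages.*

*Proof.* We construct an increasing sequence of finite partial networks Δ, starting with one vertex. A strand of T(Δ) is *closed* if it has period m and queries only real edges. Otherwise it is *open*. We maintain two invariants.

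- **(I1)** If a closed strand contains a wild passage, the cycle of that passage queries only real edges and has the same wild passages as the strand.
- **(I2)** An open strand crosses real edges at fewer than ρ³ markers and has at most one wild passage.

By (3.1), an open strand consists of a backward ray, a *core* of at most ρ³ passages, and a forward ray. Passages on rays are tame. Initially every core is a single passage, so the invariants hold.

*Selection.* Select all open strands that query a real edge. There are finitely many, and we can find them, because a truncated letter queries a given edge from only a finite, computable set of points. For bookkeeping, we may also select finitely many open strands having a passage that starts at a vertex of Δ.

If a selected strand has a wild passage, select the strands of all wild passages in its cycle. By the invariants, these are distinct open strands. They form a *team*, and their wild passages are its *anchors*. A selected strand with no wild passage is a team by itself, with any one core passage as its anchor.

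Measure depth from Δ. The selected cores and their cycles stay at depth less than 2ρ, so the selected rays start at depth at most 2ρ. By (F3), the spines of distinct selected rays are disjoint beyond depth 4ρ. Indeed, two rays that cross the same edge in the same direction at the same marker belong to the same strand.

*Splicing.* Take two cyclically consecutive anchors of a team. If the team has a single anchor, take it at positions k and k+m. Apply (F4), halfway between the anchors, to the forward ray of the first and the backward ray of the second, and splice these rays. Earlier passages of the rays cannot reach the removed edges, since ρ² > ρ.

Do this for every consecutive pair. Each selected ray runs for at least ρ⁵/3 markers before its splice, so the splices do not interfere with one another. Each team becomes one strand of period m.

Let Δ′ consist of Δ and all edges queried by these strands and by the cycles of their wild passages. The spliced network is T(Δ′), and (I1) holds for Δ′.

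*Verification of (I2).* Let 𝔰 be an open strand of T(Δ′). By (3.1), it crosses edges of Δ′ at an interval of markers. Call a subinterval *plain* if no new splice is queried at or between its markers.

Along a plain subinterval, 𝔰 follows a strand 𝔰° of T(Δ). This strand is neither closed nor selected, since otherwise 𝔰 would be closed. It therefore queries no edge of Δ, and its core is a single passage.

Each spine of 𝔰° has fewer than 10ρ edges in Δ′. Otherwise its (10ρ)-th edge lies in Δ′, at a depth δ ≥ 10ρ, and so is within distance ρ of a selected spine. The two spines then coincide between depths δ−3ρ and δ−2ρ. By (F3), 𝔰° would be selected. Consequently a plain subinterval has fewer than 20ρ markers, and its marker edges have diameter less than 22ρ.

If the interval is empty, 𝔰 has a one-passage core. If it is nonempty and 𝔰 never queries a new splice, then 𝔰 = 𝔰°. In both cases (I2) holds.

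In the remaining case, every marker edge of the interval lies within distance 25ρ of a new splice. Distinct new splices are more than ρ² apart, so this is always the same splice. Near it, the network and its real edges are as in (F4b). Hence the interval has fewer than ρ³ markers, and all passages of 𝔰 are tame.

*Heights.* We assign numbers ω(v) ≥ 0 to vertices, with ω = 0 at the first vertex, and put ht(p,v) = ht(p)+ω(v). Extend ω along free edges so that their two ends have equal height.

Choose Λ to bound the total change of height, apart from changes across edges, in any evaluation of |g|+ρ letters. We maintain that heights differ by at most Λ across each real edge.

The two ports of a new splice are connected in T(Δ) by following one strand to its anchor, then the cycle if the team has one, and then the next strand. This route crosses edges of Δ at most 3ρ⁴ times. The two heights therefore differ by at most (3ρ⁴+1)Λ.

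On the lower side, the ray has at least ρ⁵/4 marker edges below which no other selected ray goes. Below each such edge, increase ω by at most Λ. This suffices to equalize the two heights, and it leaves ω unchanged on Δ.

*The limit.* Use the bookkeeping to ensure that every passage starting at a vertex of some Δ eventually lies on a closed strand. Since every letter of Z is a marker, every port is eventually used. The union is a computable network with the required properties. ∎

## 4. Deriving the relation

A *J-extension* of Ω′ is a disjoint union of copies of Ω′ in which the involutions y_ι for ι ∉ J have been redefined arbitrarily. A *spelling* of a format replaces each occurrence of a letter of Z by a spelling from Lemma 2.

**Proposition 4.** *Suppose we are given a spelled format satisfying (F1), a finite σ-invariant set J, and the values of the diagonal maps on J. We can compute a finite list of requests such that:*

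1. *if Π makes these requests, the spelled word is trivial in G;*
2. *for every base Ω over which the format is good and J is adequate, the requests hold in every J-extension of Ω′.*

The list does not depend on Ω. This will be essential in §6.

*Proof.* For f ∈ {a,q,e_x}, let f_J = ∏[f[ι]]_ι, where ι ranges over the active indices in J. This is a word over A that acts as the truncation of f. Define the *tail* f′ = ff_J⁻¹. Fix a J-extension M, and let D be the union of the sets c_ι(M) for active ι ∉ J. Then D misses O. Each request below will be seen to hold in M.

**Step 1: moving a tail into a register.** Let r ∈ {1,2,8}. For active ι, the word t_ι = χ(0,r,ι)τ_ιχ(0,r,ι) exchanges c_ι(p) and c_rc_ι(p). Put

δ_r = (∏ t_ι)⁻¹t_{r,Q},

with the product over active ι ∈ J. Then δ_r exchanges p and c_r(p) for p ∈ D. Its support lies in Q∪Q′∪R_0∪R_r.

Let t be one of these t_ι, or a letter t_{r,B} with B ≠ Q. By Lemma 1(a), (R1) and (R2), the word f⁻¹tf equals in G an explicit word over A whose support meets at most three registers. Request that f_J⁻¹tf_J equal that word. This holds in M because f and f_J agree outside D.

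Now f′ commutes with every such t. Since t_r is a product of these words followed by δ_r, (R1) gives

(4.1) f′ = δ_rφ_r(f′)δ_r⁻¹.

**Step 2: the paths of the tails.** By (F1), the letters in each class cancel in nested pairs. Write a machine letter as x = f′x̄, where x̄ is f_J or q_Jσ. In each pair of machine letters, replace the first by f′x̄ and the second by x̄⁻¹f′⁻¹.

The spelled word becomes a product s_1⋯s_N of *steps*. Each step is a letter of A, a word x̄^{±1}, a factor from Lemma 2 or its inverse, or a tail f′^{±1}. Let u_k be the product of the non-tail steps among the first k. We claim that in M:

- (i) u_N acts trivially.
- (ii) If k,l are paired tail steps, then u_k⁻¹ and u_l⁻¹ agree on D.
- (iii) If k,l are tail steps in different classes, then Du_k⁻¹ and Du_l⁻¹ are disjoint.
- (iv) If p ∉ O, then pu_k equals p or lies in O. It lies in O when k is a tail step.

Continue to call (k,p) wild if it is wild in its copy of Ω′. Redefining y_ι outside J changes neither the markers nor the tame passages. Each block is a permutation, so it also has the same set of endpoints of wild passages as before.

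From such an endpoint, the strand and the cycle lead to the same next wild passage, by Proposition 3. So they still have the same sequence of wild passages. Cycles still close up, because the letters are involutions. Strands with no wild passage are unchanged. This proves (i).

If k is a tail step and pu_k ∈ D, then the passage containing step k is wild. On its cycle, the point at the paired step l is also pu_k. That passage is therefore wild too, and lies on the same strand. This proves (ii). All wild passages of a strand belong to one class, which proves (iii).

Finally, if p ∉ O, then (m,p) is wild and is the only passage in its cycle. Every other passage of its strand is tame, which proves (iv).

**Step 3: making room.** Choose ι ∈ (𝓛×ℤ)∖J, and put

η = ∏_{r=1}^{12} χ(r,r+12,ι).

This involution exchanges R_r with c_{r+12}c_ι(M), which misses O. Conjugate every step by η, and keep the notation s_k and u_k.

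Tails commute with η by (R1), and η fixes D. So (i)–(iii) remain true. Put C = R_4∪R_5∪R_6. By (iv),

(4.2) Cu_k misses R_1,R_2,R_3,R_7,…,R_12, and it misses D when k is a tail step.

Each original step had support meeting at most three of R_1,…,R_24. It thus commutes with χ(r,r+12,ι) for two values r_1,r_2 ∈ {8,…,12}. We may write the conjugated step with support missing R_{r_1} and R_{r_2}.

There is a word ν_k over A, with support missing R_8,…,R_12, that exchanges c_r(p) and c_{r+3}(p)u_k for r = 1,2,3. To construct it, start with the exchanges c_r(p) ↔ c_7c_{r+3}(p). Conjugate by φ_7(u_k), and then by the product of the t_{7,B} over all parts B other than the nine registers listed in (4.2). We take ν_N = ν_0, and ν_k = ν_{k−1} at tail steps.

Our word is conjugate to ∏ν_{k−1}⁻¹s_kν_k.

For a non-tail step, the factor u = ν_{k−1}⁻¹s_kν_k fixes R_1,R_2,R_3,R_{r_1},R_{r_2} pointwise. Let t be the product of the t_{r_2,B} over the other parts, and put h_k = t⁻¹φ_{r_2}(u)t. Request u = h_k. Both supports miss R_{r_1}.

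For a tail step, request that ν_k commute with δ_8. This holds by (4.2), and both supports miss R_9. By (4.1) and (R1), ν_k then commutes with s_k. Put h_k = s_k.

Our word is now conjugate to h_1⋯h_N, and the support of each h_k misses R_1,R_2,R_3.

**Step 4: cancellation.** Let v_k be the product of the non-tail h_i with i ≤ k. It acts as ν_0u_kν_k. By (4.2), statements (i)–(iii) hold with v in place of u. Request v_N = 1. Then h_1⋯h_N is the product of the elements F_k = v_kh_kv_k⁻¹ over the tail steps.

For r = 1,2, put θ_{k,r} = v_kδ_rv_k⁻¹. It exchanges pv_k⁻¹ and c_r(p) for p ∈ D. By (4.1) and (R1),

F_k = θ_{k,r}φ_r(h_k)θ_{k,r}⁻¹.

For paired steps k,l, request θ_{k,1} = θ_{l,1}. This holds by (ii), and gives F_l = F_k⁻¹.

For steps k,l in different classes, request that θ_{k,1} commute with θ_{l,2}. This holds by (iii). The support of θ_{k,1} misses R_2, and that of θ_{l,2} misses R_1. So (R1) shows that F_k and F_l commute.

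All these requests have support missing R_3. We can now sort ∏F_k by classes, and within each class the factors cancel in nested pairs. ∎

## 5. Almost all words are good

**Proposition 5.** *Suppose Π enumerates only finitely many words. Let 𝓑 be a finite set of bases, and let J_0 be a finite set of indices containing all port indices in use in them. Suppose G acts on every network over a base in 𝓑 with Z∩J_0 = ∅. Let S be a finite set of even words generating Γ.*

*Then there is Z, disjoint from J_0, with the following property. With probability tending to 1, a uniformly random word of length n over S^{±1} is conjugate in G to a spelling of a format that is good over every base in 𝓑.*

*Proof.*

**Step 1: a special word.** Choose port indices β, γ and five more, all outside J_0. Their spellings lie in Γ. Among the last five, choose three whose spellings are represented by S-words of the same length parity. Call them the *variants*. Let Z consist of β, γ and the variants.

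Choose a word ξ over X∪Z, divided into markers and blocks, as follows.

- It begins and ends with the marker γ, and all its markers are β or γ.
- Deleting its X-letters leaves a word with no two adjacent letters equal.
- Every letter of X∪Z occurs twice as a one-letter block. These blocks are the *tools*.
- Its only other nonempty blocks are t_0 and t_1⁻¹, in one subword β t_0 γ t_1⁻¹ β.

For a large integer s, put α = (βγ)^s. For each variant ε, put

𝔪(ε) = α⁻¹ξεξ⁻¹α.

Here inversion reverses a word. We call ξεξ⁻¹ the *centre* of 𝔪(ε). Its letter ε is a marker, and ξ⁻¹ is divided as the mirror image of ξ.

The word α⁻¹ξ represents an element of Γ. So for every large L of a suitable parity, each 𝔪(ε) has a spelling represented by an S-word of length L. Fix these three S-words and their inverses.

Extend the random word to a bi-infinite random word, and cut it into *chunks* of length L. Put θ = (2|S|)^{−L}/2. Using extra randomness, *mark* each chunk independently with probability θ, so that a marked chunk is one of the six fixed words, chosen uniformly.

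The *skeleton* consists of the unmarked chunks and the positions of the marks. Given the skeleton, the variants are independent and uniform. To *expand* the word, replace each marked chunk by 𝔪(ε) and write the other chunks over X. Since G acts, expansion does not change the action of a chunk.

Summing over the three variants replaces the law of a chunk by a measure at most twice the uniform one. Hence:

(5.1) The probability that some choice of variants causes an event concerning t chunks is at most 2^t times the probability of that event for a uniform word.

**Step 2: two estimates.** For each base, let T be the free completion of one vertex. It contains branches of every type. Extend heights to T so that they do not change across edges.

The three variants generate a free action of ℤ/2∗ℤ/2∗ℤ/2 on the points of T. By [K], the corresponding ℓ² representation of Γ has no almost invariant vectors. The Markov operator of S is symmetric with nonnegative entries, so its norm is some μ < 1. We may use one μ for all the bases. Thus:

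(5.2) The walk is at any prescribed point after u steps with probability at most μ^u.

Each letter changes height by a bounded amount. For each active ι, a machine letter queries a given edge from at most 2κ points of c_ι(M). Other letters query it from at most two points. By (2.1):

(5.3) A fixed word queries a given edge from only O(t²) points of height at most t.

A *forward walk from chunk i* starts at the entry of a γ-branch, taken at height 0. It reads α and then the expanded chunks i+1, i+2, …. Backward walks are defined symmetrically.

A marked chunk *returns* if one of its forward or backward walks queries the top edge, for some base, some entry and some choice of variants. This depends only on the skeleton.

Given that chunk i is marked, (5.1)–(5.3) bound the probability of such a query in the t-th chunk read by

θ + C∑_{u≥s/C} u²μ^u if t = 1, and C_s 2^t L(Lt)²μ^{L(t−1)} if t ≥ 2.

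Here C is independent of s and L, and C_s is independent of L. For t = 1, the term θ covers the case that this chunk is marked. Otherwise the walk needs a number of letters proportional to s to get back across α.

A marked chunk is *stale* for a given walk if the edge crossed by the first marker of its centre has been queried earlier in that walk. Once an edge has been queried, it can play this role only if the walk is at one of two specified points when the marked chunk begins. Both points are at distance at least 2s−1 from the edge. By (5.2), the probability that a query made t chunks earlier has this effect is at most

θ + C∑_{u≥s/C} μ^u if t = 1, and C_s Lμ^{L(t−1)} if t ≥ 2.

These bounds hold conditionally on the mark and on all chunks more than t places earlier.

Choose s and then L so large that all these bounds, summed over t, bases, entries and directions, total less than 1/100, and so that 2μ^L < 1/2.

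**Step 3: the format.** Put H = ⌈log²n⌉ and ρ = H^{10}. Summed over all positions and walks in our word, the events above with t > H have probability o(1). This remains true when the word is read cyclically for less than one turn, treating the leftover letters as a short unmarked chunk.

The events with t ≤ H can be treated in residue classes modulo 2H+1, where the conditional bounds allow us to apply the Azuma–Hoeffding inequality. With probability 1−o(1), every run of H³ consecutive chunks in our word contains:

- at least 0.9θH³ marked chunks;
- at most 0.1θH³ marked chunks that return;
- at most 0.1θH³ marked chunks that are stale for any one walk starting more than H chunks, and less than half a turn, before the run in its direction of reading.

*Keep* the marked chunks that do not return and are more than H chunks from both ends. In the expanded cyclic word, use the markers and blocks of the kept centres. Each stretch between consecutive kept centres is one further block. Blocks have length O(H³), and the number of kept centres is of order n.

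Each letter of X occurs an even number of times in the blocks, since the words of S and the words 𝔪(ε) have this property. If a letter of Z occurs an odd number of times in the blocks, turn one of its tools into a marker.

Condition (F2) holds inside a centre because its Z-letters form a reduced word and its X-blocks make no queries at entries. Between centres it holds because kept chunks do not return. For the block that wraps around, we also use the cyclic estimate for t > H.

**Step 4: condition (F1).** The marked chunks that do not return form a stationary ergodic process of positive density. Its joint law with the word is invariant under inversion. By the ergodic theorem, blocks equal to a given word and blocks equal to its reverse have the same limiting frequency. Also, the limiting proportion of letters in blocks of length greater than B tends to 0 as B → ∞.

Greedily pair the nonempty blocks other than tools with their reverses, at cyclic distance at least ρ⁵. For each word, the number left over is at most the difference of the two counts plus O(ρ⁵). The unpaired blocks therefore have total length o(n).

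Treat the unpaired blocks one at a time. At least half of the centres still have no used tools. From these centres choose tools that spell the reverse of the block, in cyclic order, at distance at least ρ⁵ from each other and from the block. There is room because H³ρ⁵ = o(n). The block and these tools form a class.

For each letter, the number of remaining tools is even and of order n. Pair the first half with the second half, in order. Make each empty block a class, and rotate the word so that one of them is last. With probability 1−o(1), every variant occurs as a marker. This gives (F1).

**Step 5: condition (F3).** Condition on everything except the variants of kept chunks. Along a spine, the positions of markers are now fixed, and so are all labels other than these variants. There are polynomially many spine segments of length ρ to consider, and each contains at least H distinct variant markers.

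Take two segments for which the conclusion of (F3) fails. For their labels to agree, each variant of the first must equal a fixed letter or the variant of a different chunk. There is at most one exception, which can occur when the directions are opposite.

Each variant enters at most two of these equations. At least (H−1)/3 of them are therefore independent, and the labels agree with probability at most 3^{−(H−1)/3}. A union bound gives (F3).

**Step 6: condition (F4).** After its first complete kept centre, each of the two rays is a walk as in Step 2. Its earlier passages cannot reach the middle third of the window.

That middle third contains a run of H³ chunks away from the ends of the word. By Step 3, the run contains a kept chunk that is stale for neither walk. Take k to be its marker γ between t_0 and t_1⁻¹. Neither ray has queried that edge before. The forward ray arrives in R_0 and the backward ray in R_1. This proves (F4a).

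For (F4b), condition also on the variants inside the window. This fixes the spliced tree and Σ, for each possible k and pair of entries. Any ρ³ consecutive markers contain, in their interior, at least H variant markers outside the window.

Averaging over each of these variants applies an operator of norm 2√2/3, by [K]. All other letters act by permutations. So the probability of going from a given port of Σ to another is at most (2√2/3)^H. There are polynomially many choices of windows, ports and starting markers. A union bound completes the proof. ∎

## 6. Proof of the theorem

By the recursion theorem, the program Π may use the presentation of G.

The property that a finite set of even words generates Γ is c.e., since we know a finite generating set of Γ. We can therefore list all pairs (S_j,W_j), j ≥ 1, where S_j is such a set and W_j is a c.e. set of words over S_j^{±1}. We list each pair infinitely often.

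Stage j produces a finite nonempty list 𝒞_j of *certificates* and a finite set J_j of indices. A certificate consists of an S_j-word, a spelled format, and a derivation that the two are conjugate in G. At some later time, Π may *commit* to one certificate in 𝒞_j.

A *scenario* at stage j chooses one certificate from each 𝒞_i with i < j, agreeing with the commitments made so far. There are finitely many scenarios. Each determines bases Ω_0,Ω_1,…,Ω_{j−1} by successive applications of Proposition 3. These are defined because an initial segment of a scenario was itself a scenario at the earlier stage.

**Stage j.** Compute the values of q provisionally, as though Π will never enumerate another word, and let κ be one more than the total length of the words enumerated so far. Then do the following.

1. Search for five port indices outside J_1∪⋯∪J_{j−1}, an integer n_j ≥ j, and certificates for at least a proportion j/(j+1) of the S_j-words of length at most n_j. Every format must be good over Ω_{j−1} in every scenario. Let 𝒞_j be the list found.
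2. Choose J_j adequate for all these formats and bases. Wait until the step count exceeds the position i of every index of J_j on a line ℓ(i,k). The provisional values on J_j are now the true values.
3. Run W_1,…,W_j for j steps. Suppose we have not committed for i, and W_i has enumerated a word with a certificate in 𝒞_i. Commit to that certificate, and make its requests from Proposition 4.

Words are enumerated only in item 3.

**Every stage finishes.** Suppose the search at stage j never ends. Then Π enumerates only finitely many words, and the provisional values are the true ones.

Fix a scenario. Every network over Ω_{j−1} that uses new port indices is a J_i-extension of Ω_i for each i < j. By Proposition 4, it satisfies all requests made so far. Hence G acts on it.

Proposition 5 now applies to the bases of all the scenarios. It supplies the certificates for all large n_j. Since goodness is decidable, the search ends, a contradiction.

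**The group is infinite.** From each 𝒞_j choose the committed certificate if there is one, and the first certificate otherwise. Every initial segment of these choices is a scenario. We obtain bases Ω_j = Ω_{j−1}×V_j.

Identify Ω_{j−1} with its copy at the first vertex of V_j, and take the union. Give each port index the involution defined at the stage that uses it, and the identity if it is never used. The resulting model is a J_j-extension of every Ω_j. All requests hold in it, so G acts on it. Since ϑ acts with infinite order, G and Γ are infinite.

**Immunity.** Let S be any finite generating set of Γ, represented by even words. Let W be a c.e. set of S-words that are nontrivial in Γ.

If (S_j,W_j) = (S,W), then Π never commits for j, because Proposition 4 would then make a word of W trivial. So W contains no word certified in 𝒞_j, and

d_{n_j}(W) ≤ 1/(j+1).

This holds for infinitely many j.

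Apply this to the set of words that a partial algorithm declares nontrivial. The trivial words have density zero, since return probabilities of simple random walk on an infinite group tend to zero. The algorithm's halting set therefore has lower density zero.

Finally, suppose a partial algorithm halted on a generic set of freely reduced words. The group Γ is not cyclic, so |S| ≥ 2, and the halting proportion on spheres of the free group would tend to 1. The free reduction of a long random word has length tending to infinity in probability, and is uniform given that length. Reducing first and then running the algorithm would thus halt on a generic set of all words. We have just shown this to be impossible. ∎
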